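# Algebraic cobordism of arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every field $F$ we determine the bigraded homotopy groups of $\mathbf{MGL}$, integrally and as a module over the Lazard ring. They are the homology of an explicit complex that depends only on the motivic cohomology of $F$. As applications we express the algebraic $K$-groups of any field through its motivic cohomology, and we solve the additive extension problems left open in Kylling's computation for real number fields.

## 1. Introduction

The coefficients of algebraic cobordism over a field $F$ form a bigraded module over the Lazard ring $L=\mathbb Z[x_1,x_2,\dots]$. The slice spectral sequence approaches this module from $H^{*,*}(F;\mathbb Z)\otimes L$. Kylling [Ky, Theorem 6.1] found the $E^\infty$-page for number fields. When $F$ has a real place, this gives $\mathbf{MGL}_{*,*}(F)$ only up to extension. We compute the module itself, over every field.

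To describe the answer, represent the motivic complexes of $F$ by a bigraded complex $C$ of torsion-free groups with $dC\subset 2C$. Then $C/2=H^{*,*}(F;\mathbb Z/2)$. In characteristic different from $2$ this is $\mathsf k(F)[\tau]$, where $\mathsf k=K^M_*/2$. Write $C=C_{\rm ev}\oplus C_{\rm odd}$ according to the parity of $b-a$ in cohomological bidegree $(a,b)$. Put $v_k=x_{2^k-1}$ and $\rho=\{-1\}$. Define an $L$-linear operator on $C/2\otimes L$ by

$$\Theta(\xi\tau^i)=\sum_{k\ge1}\binom{i}{2^k}\rho^{2^{k+1}-2}\,\xi\,\tau^{i-2^k+1}v_k\quad(i\text{ even}),\qquad \Theta(\xi\tau^i)=0\quad(i\text{ odd}),\tag{1.1}$$

for $\xi\in\mathsf k(F)$. In characteristic $2$ put $\Theta=0$. Our complex is the following lattice in $C\otimes L\otimes\mathbb Q$:

$$\Lambda(C,\Theta)=\{\,c+\tfrac12c' : c\in C_{\rm ev}\otimes L,\ c'\in C_{\rm odd}\otimes L,\ \bar c'=\Theta\bar c\,\}.\tag{1.2}$$

Theorem 6.1 gives an isomorphism of bigraded $L$-modules

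$$\mathbf{MGL}_{*,*}(F)\cong H_{*,*}\,\Lambda(C,\Theta).$$

There is no hypothesis on the characteristic, the roots of unity, the orderings or the cohomological dimension of $F$. The isomorphism involves choices, and we make no claim about products other than those with elements of $L$.

The algebraic $K$-groups of $F$ follow in Corollary 6.2. Theorem 7.1 lists all additive extensions over a real number field. For example, $\mathbf{MGL}_{-1,-4}(\mathbb Q)=\mathbb Z/480$, an extension that is invisible in $K_7(\mathbb Q)=\mathbb Z/240$.

The proof writes $2$-complete cobordism of $F$, up to a small correction, as the fiber of a map between the cobordism of two ind-étale $F$-algebras. These behave like algebras over $\mathbb R$ and over $\mathbb C$. We approximate both by cell complexes whose ordinary homology computes their homotopy. We then follow the Chern character through this approximation to obtain the integral statement.

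### Previous work

The $2$-complete coefficients over $\mathbb R$ go back to Hu and Kriz [HK]; see also [Hi] and [Ky, Theorem 5.8]. We use them as an input. Ormsby and Østvær [OØ] treat the $2$-complete case over $\mathbb Q$. Bachmann, Burklund and Xu [BBX] compute the $\ell$-complete coefficients of fields containing all $\ell$-power roots of unity, as part of their study of motivic stable stems. Bachmann and Hopkins [BHop] compute the $p$-complete coefficients in characteristic $p$. In $K$-theory, Kahn [Ka] splits the motivic filtration with finite coefficients for non-exceptional fields, and Rognes and Weibel [RW] treat number fields at the prime $2$.

Several ingredients are borrowed. The Koszul complex of Section 4 is an integral form of the Ext computation in [HK] and [Hi]. The use of spherical monoid rings follows [HHR]. The cover in Section 2 expresses the Dwyer–Friedlander model $\mathbb{RP}^\infty\vee S^1$ for $\mathbb Z[\frac12]$ [DF], which Bachmann and Østvær [BØ] brought to motivic homotopy theory.

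### Organization of this paper

Section 2 collects facts on motivic cohomology, and Section 3 introduces cell models. Section 4 builds a model over the real numbers. Section 5, the technical core, treats an arbitrary field at the prime $2$. Section 6 assembles the primes, and Section 7 specializes to number fields.

### Notation

An element of bidegree $(p,w)$ has *stem* $p-w$ and *degree* $p-2w$. We place $H^{a,b}$ in bidegree $(-a,-b)$ and $x_n$ in bidegree $(2n,n)$. The symbols $\pi_n$, $H_n$ and the term "$n$-connective" refer to degree. All complexes and modules are bounded below in stems, except where $\rho$ is inverted.

| Symbol | Meaning |
|---|---|
| $\bar c$ | reduction of $c$ modulo $2$ |
| $v_k$ | $v_0=2$; for $k\geq1$, $x_{2^k-1}$, chosen to vanish in $\pi_*MO$ as in [Ky, §5] |
| $I_k$, $\mathfrak m$ | the ideals $(v_0,\dots,v_{k-1})$ and $(x_1,x_2,\dots)$ |
| $k\in i$, $s(i)$ | $2^k$ occurs in the binary expansion of $i$; the number of such $k$ |
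| $\nu_2$ | the $2$-adic valuation |
| $\operatorname{res}$, $\operatorname{tr}$ | restriction and transfer for adjoining $\sqrt{-1}$ |

## 2. Motivic cohomology of fields

In this section we check that (1.2) is a complex, construct a Galois cover of $F$, and record a fact about quadratic forms. We use the norm residue theorem [V] throughout.

### The twisted complex

Call a bigraded complex *minimal* if it is torsion free and $dC\subset 2C$.

**Lemma 2.1.** *The motivic complexes of $F$ have a minimal representative $C$. For any such $C$, the lattice $\Lambda(C,\Theta)$ is a subcomplex of $C\otimes L\otimes\mathbb Q$.*

*Proof.* A complex of abelian groups is equivalent to the sum of its homology groups, so it suffices to represent one group $A$. We use Banaschewski's torsion-free cover. Let $E$ be an injective hull of $A$, let $A_0=\{f:\mathbb Q\to E\mid f(1)\in A\}$, and let $A_1=\{f\mid f(1)=0\}$. Then $A_0/A_1=A$. Also $A_1\subset2A_0$, because $A$ contains every element of order $2$ in $E$.

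The reduction of $d/2$ is the Bockstein $Q_0(\xi\tau^i)=i\rho\xi\tau^{i-1}$. The even part of $d(c+\frac12c')$ reduces to $Q_0\Theta\bar c$, and its odd part is integral. So we need $\Theta Q_0\Theta=0$. This can be checked in $\mathbb F_2[\rho,\tau]\otimes L$. On even powers of $\tau$, the operator $\partial=Q_0\Theta$ is a Koszul differential and $\rho\Theta=\tau\partial$. Hence $\Theta\partial=0$. ∎

We use (1.2) for other torsion-free complexes as well, with an operator $\Theta$ from even stems to odd stems having coefficients in $\mathfrak m$. Filtering $\Lambda(C,\Theta)$ by the weight in $L$ gives the associated graded $C\otimes L$. So a quasi-isomorphism that commutes with $\Theta$ modulo $2$ induces a quasi-isomorphism of the twisted complexes.

### A Galois cover

For an odd prime $\ell$ put $\mathcal O^+=\mathcal O=\mathbb Z[\frac1\ell,\mu_{\ell^\infty}]$, and let $\gamma$ be a topological generator of its Galois group.

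For $\ell=2$ let $\mathcal O\subset\mathbb C$ be the ring of $2$-integers in the maximal pro-$2$ extension of $\mathbb Q$ unramified outside $\{2,\infty\}$. Let $\Pi$ be its Galois group, $\sigma$ complex conjugation, and $\mathcal O^+=\mathcal O^\sigma$. Choose $\gamma\in\Pi$ with cyclotomic character $5$. It fixes $\sqrt{-1}$ and moves $\sqrt2$.

In both cases, write $G$ for pullback from $\mathcal O^+$ to $\mathcal O$ followed by $\gamma-1$.

**Lemma 2.2.** *Let $f^+$ and $f$ be the maps from $\operatorname{Spec}\mathcal O^+$ and $\operatorname{Spec}\mathcal O$ to $\operatorname{Spec}\mathbb Z[\frac1\ell]$. The sequence of étale sheaves*
$$0\to\mathbb F_\ell\to f^+_*\mathbb F_\ell\xrightarrow{G}f_*\mathbb F_\ell\to0$$
*is exact. For $\ell=2$ we have $H^{*,*}(\mathcal O;\mathbb Z/2)=\mathbb F_2[\tau]$ and $H^{*,*}(\mathcal O^+;\mathbb Z/2)=\mathbb F_2[\rho,\tau]$.*

*Proof.* For odd $\ell$ this is the usual sequence for a procyclic group. Let $\ell=2$. The ring $\mathcal O$ has no connected double cover. Ideal classes of $2$-power order capitulate in Hilbert $2$-class fields, and Brauer classes of order $2$ die in the cyclotomic tower. Since $\mathrm{cd}_2\,\mathcal O\le2$, its higher mod $2$ étale cohomology vanishes.

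It follows that $\mathcal O^+$ has the étale cohomology of $\mathbb R$. The motivic statements follow from the Beilinson–Lichtenbaum comparison over Dedekind rings [Ge]. It also follows that
$$H^*(\Pi;\mathbb F_2)=H^*_{\text{ét}}(\mathbb Z[\tfrac12];\mathbb F_2)=\mathbb F_2[\rho]\oplus\mathbb F_2\cdot\{2\}.$$

Put $Q=f^+_*\mathbb F_2/\mathbb F_2$. The long exact sequence gives $H^1(\Pi;Q)=0$ and $H^0(\Pi;Q)=\mathbb F_2$, generated by the character of $\sqrt2$. Since $\gamma$ moves $\sqrt2$, the map $Q\to f_*\mathbb F_2$ is bijective on invariants. A nonzero discrete $\mathbb F_2$-representation of a pro-$2$ group has nonzero invariants. So the kernel vanishes, and then so does the cokernel. ∎

For $\ell\ne\operatorname{char}F$ put $F^+=F\otimes\mathcal O^+$ and $F'=F\otimes\mathcal O$. These are filtered colimits of finite étale $F$-algebras. Let $r$ denote pullback from $F$ to $F^+$, and put $F_1=F\otimes\mathbb Z[\sqrt{-1}]$.

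**Lemma 2.3.**

(a) *The mod $\ell$ motivic complex of $F$ maps to the fiber of $G$ on the complexes of $F^+$ and $F'$. The cofiber of this map has homology only in stem $-1$.*

(b) *For $\ell=2$, the image of $r:\mathsf k(F)\to\mathsf k(F^+)$ is $\ker G$. It contains $\rho\,\mathsf k(F^+)$, and $\rho\cdot\ker r=0$.*

(c) *For $\ell=2$, a class of $\mathsf k(F')$ fixed by $\sigma$ and $\gamma$ comes from $\mathsf k(F_1)$.*

*Proof.* Lemma 2.2 gives a fiber sequence of étale complexes, and the motivic complexes are their truncations. This proves (a). Part (b) follows from the long exact sequence, because $\rho=0$ in $\mathsf k(F')$. For (c), apply (b) to $F_1$. Here $F_1^+=F'$, and $G$ has components $\gamma-1$ and $(\gamma-1)\sigma$. ∎

### Quadratic forms

We identify the stem $0$ homotopy of the motivic sphere with $K^{MW}_*$. Its quotient by the hyperbolic form $h$ is $I^*$, the powers of the fundamental ideal [Mo].

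**Lemma 2.4.** *Let $A$ be an ind-étale algebra over a field of characteristic not $2$. Suppose $\xi\in\mathsf k_n(A)$ and $\rho^m\xi=0$, where $m\ge1$. Then $\xi$ has a lift $g\in K_n^{MW}(A)$ such that $g\rho^{m-1}$ is a transfer from $A\otimes\mathbb Z[\sqrt{-1}]$.*

*Proof.* We may assume that $A$ is a field not containing $\sqrt{-1}$. If $m=1$, then $\xi$ is a transfer in $\mathsf k$, and we lift a preimage.

If $m\geq 2$, then $\xi$ lifts to an element of $I^n$ killed by $2^m$. This is clear if $\rho^m=0$, which always holds in positive characteristic. Otherwise the annihilator of $\rho^m$ is generated by symbols $\{u\}$ of length one [OVV, Theorem 3.3]. These satisfy $2^m\langle\!\langle u\rangle\!\rangle=0$ by the Arason–Pfister Hauptsatz.

An element of $I^{n+m-1}$ killed by $2$ is a Scharlau transfer from $I^{n+m-1}(A(\sqrt{-1}))$ ([AE], [EKM, Theorem 40.3]). The motivic transfer induces the Scharlau transfer of the trace: it does so on $GW$ [Ho2], and it commutes with $\eta$. Finally, multiples of $h=\operatorname{tr}(1)$ are transfers. ∎

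## 3. Cell models and the Chern character

In this section we set up the comparison between cobordism and the homology of cell complexes.

We work with $\mathbb Z$-graded spectra, where $\pi_{p,w}X=\pi_{p-2w}X_w$. For a motivic spectrum $\mathbf E$ and a ring $A$, let $\Gamma(A,\mathbf E)$ be the graded spectrum with homotopy $\mathbf E_{*,*}(A)$. Let $\hat\Gamma(A,\mathbf E)$ be its $\ell$-completion. These functors take ring spectra to graded $E_1$-rings. For $\mathbf{MGL}$ the structure refines to $E_\infty$, by periodization [BHoy, §16].

Let $R=\mathbb S[x_1,x_2,\dots]$ be the spherical monoid ring, so that $\mathbb Z\otimes R=L$. Multiplying the maps from the free $E_1$-rings $\mathbb S[x_n]$ gives an $E_1$-map $R\to\Gamma(\mathbb Z,\mathbf{MGL})$. For an $R$-module $X$ write $X/\mathfrak m=\mathbb S\otimes_RX$ and $H_*X=\pi_*(\mathbb Z\otimes X)$.

The Hopkins–Morel theorem says that
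$$\Gamma(A,\mathbf{MGL})/\mathfrak m=\Gamma(A,\mathbf M\mathbb Z),$$
and that the slices of $\mathbf{MGL}$ are $\Sigma^{2q,q}\mathbf M\mathbb Z\otimes L_q$. It is proved in [Ho1] and [Sp] after inverting the residue characteristics, which suffices when $\operatorname{char}F=0$. The integral statement is [BHop, Theorems 7.2 and 7.3]. Cobordism of a field vanishes in negative stems, and $2$-complete cobordism of rings of $2$-integers vanishes in stems below $-1$ [Sp].

**Lemma 3.1.** *An $R$-module map is an equivalence if it is one modulo $\mathfrak m$. An additive section of $\pi_*X\to\pi_*(X/\mathfrak m)$ induces an isomorphism $\pi_*(X/\mathfrak m)\otimes L\cong\pi_*X$.*

*Proof.* Filtering $R$ by weight filters $X$, with quotients $X/\mathfrak m\otimes L_q$. The filtration is finite in each stem. A section makes the spectral sequence collapse and splits it. ∎

**Definition 3.2.** A map of $R$-modules $W\to X$ is a *model* if some $L$-submodule $S\subset\pi_*W$ maps isomorphically onto both $H_*W$ and $\pi_*X$.

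For a complete torsion-free bigraded group $U$, let $M(U)$ be the completed wedge of spheres on a topological basis, and put $R[U]=R\otimes M(U)$. Homotopy classes of maps from $M(U)$ to a complete spectrum $X$ are the homomorphisms $U\to\pi_*X$. Such groups $U$ are projective among complete groups. In particular, the kernel of a map between two of them is a direct summand.

A *splitting* of an $R$-module $X$ is a section of $X_{\mathbb Q}\to(X/\mathfrak m)_{\mathbb Q}$. It gives a *Chern character*
$$\mathrm{ch}:X\to X_{\mathbb Q}\simeq R\otimes(X/\mathfrak m)_{\mathbb Q}.$$
A map $W\to X$ between split modules has a *defect* $(W/\mathfrak m)_{\mathbb Q}\to(X/\mathfrak m)_{\mathbb Q}\otimes\mathfrak m$, which measures its failure to commute with the sections. A *split map* is a map with a nullhomotopy of its defect.

To obtain natural splittings, form the ring spectrum
$$\mathbf P=\mathbf{MGL}\times_{\mathbf M\mathbb Z\wedge\mathbf{MGL}}\mathbf M\mathbb Z.$$
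We have $\mathbf M\mathbb Z\wedge\mathbf{MGL}=\mathbf M\mathbb Z[b_1,b_2,\dots]$. The Hurewicz map $L\to\mathbb Z[b]$ is injective, has finite cokernel in each weight, and sends $x_1$ to $\pm2b_1$. So the fiber of $\mathbf P\to\mathbf M\mathbb Z$ has slices
$$\Sigma^{2q-1,q}\,\mathbf M(\mathbb Z[b]_q/L_q),\qquad q\ge1,\tag{3.1}$$
beginning with $\Sigma^{1,1}\mathbf M\mathbb Z/2$.

Only finitely many of these slices contribute to each stem. Hence $\mathbf{MGL}\to\mathbf M\mathbb Z\wedge\mathbf{MGL}$ is a rational equivalence on $\Gamma$, on $\hat\Gamma$, and on products of the $\hat\Gamma$ over all primes. The map $\mathbf M\mathbb Z\to\mathbf M\mathbb Z\wedge\mathbf{MGL}$ therefore gives compatible natural splittings of all these modules. They are maps of $E_1$-rings under the sections of $\mathbf P$. In particular, a map $M\to\hat\Gamma(A,\mathbf P)$ gives a split map $R\otimes M\to\hat\Gamma(A,\mathbf{MGL})$.

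Write $P(A)$ for the stem $0$ homotopy of $\hat\Gamma(A,\mathbf P)$. For $A$ ind-étale over a field, $P(A)$ surjects onto the stem $0$ homotopy of $\hat\Gamma(A,\mathbf M\mathbb Z)$. By (3.1), the kernel vanishes for odd $\ell$. For $\ell=2$ it is the image of a natural map $j:\mathsf k_{*+1}(A)\to P(A)$.

For $\ell\neq\operatorname{char}F$ put
$$X^+=\hat\Gamma(F^+,\mathbf{MGL}),\qquad X'=\hat\Gamma(F',\mathbf{MGL}),\qquad X_\ell=\operatorname{fib}(G:X^+\to X').$$
By Lemma 2.3(a),
$$X_\ell/\mathfrak m\simeq\hat C_\ell\oplus D_\ell,\tag{3.2}$$
where $\hat C_\ell$ is the completion of $C$, and $D_\ell$ is a complete torsion-free group in stem $-1$. Let $J$ be the stem $0$ homotopy of $X'$.

**Lemma 3.3.** *There is a Bott element $\tau\in\pi_{0,-1}\hat\Gamma(F',\mathbf P)$ on which the Galois group of $\mathcal O$ acts by the cyclotomic character. The group $J$ is complete and torsion free, and*
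$$\pi_*X'=U\otimes L,\qquad U=J[\tau].$$
*For $\ell=2$ the sequence $0\to\mathsf k(F')\xrightarrow{j}P(F')\to J\to0$ is exact.*

*Proof.* For $\ell=2$, Lemma 2.2 and (3.1) show that $\pi_{0,*}\hat\Gamma(\mathcal O,\mathbf P)=\mathbb Z_2[\tau]$ and that $\pi_{p,*}\hat\Gamma(\mathcal O,\mathbf P)=0$ for $p<0$. For odd $\ell$, the tensor product of $\mathcal O$ with the prime field has $\mathrm{cd}_\ell\le1$. Over it, (3.1) shows that the Bott element lifts uniquely to $\mathbf P$.

Every class in $H^{*,*}(F';\mathbb Z/\ell)=(J/\ell)[\tau]$ now lifts to $\pi_*(X'/\mathfrak m)$. So that group is torsion free and equals $J[\tau]$. All of it lifts to $\mathbf P$. The remaining claims follow from Lemma 3.1 and the long exact sequence. ∎

## 4. A cell model over the real numbers

In this section $\ell=2$. We approximate real cobordism, and its quotients by powers of $\rho$, by a Koszul complex of $R$-modules.

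The tensor product over $R$ of the $R/v_k$, $k\ge0$, has one free cell $e_i$ for each $i\ge0$. This cell is the product of the top cells of the factors with $k\in i$, and it has degree $s(i)$. The cellular differential is $De_i=\sum_{k\in i}\pm v_ke_{i-2^k}$. Let $\mathcal K(a,b)$ be the subquotient on the cells $a\le i<b$. If $2^k$ divides $c$, then up to a shift in weight
$$\mathcal K(c,c+2^k)=\Sigma^{s(c)}R/I_k.\tag{4.1}$$
Its homology is $L/I_k$, concentrated in degree $s(c)$.

**Lemma 4.1.** *For each $n$ there is an $n$-connective $R$-module $\mathcal K(a,b)\langle n\rangle$ with a map to $\mathcal K(a,b)$ that is bijective on $H_{\ge n}$. The natural maps $\mathcal K(a,b)\to\mathcal K(a',b')$, for $a\le a'$ and $b\le b'$, lift to these covers. So do the connecting maps $\mathcal K(b,c)\to\Sigma\mathcal K(a,b)$, with the evident shift of $n$.*

*Proof.* Let $c^{[n]}$ be the least $c'\ge c$ with $s(c')\le n$, or $\infty$ if there is none. Put
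$$Q_n(a,b)=\mathcal K\big(a^{[n-1]},\max(a^{[n-1]},b^{[n]})\big).$$
Define the cover as the fiber of $\mathcal K(a,b)\to Q_n(a,b)$.

By (4.1), $\mathcal K(0,c)$ has homology only in degrees below $s(c)$. Also $\mathcal K(0,\infty)$ has homology only in degree $0$. So $Q_n(a,b)$ has no homology in degrees $\ge n$.

If $a^{[n-1]}\le b^{[n]}$, the cover is the fiber of $\mathcal K(a,a^{[n-1]})\to\mathcal K(b,b^{[n]})$. These modules have cells in degrees $\ge n$ and $\ge n+1$ respectively. Otherwise the cover is $\mathcal K(a,b)$, and all its cells have degree $\ge n$.

Monotonicity of $c\mapsto c^{[n]}$ gives compatible maps $Q_n(a,b)\to Q_n(a',b')$ and $Q_n(b,c)\to\Sigma Q_{n-1}(a,b)$. ∎

Note that the cover is zero when $H_{\ge n}=0$. Let $S_n$ be the image of $\pi_n\mathcal K(a,b)\langle n\rangle$ in $\pi_n\mathcal K(a,b)$. By the Hurewicz theorem, $S_n$ maps isomorphically to $H_n$. By the lemma, these subgroups are preserved by the long exact sequences. We extend $\langle n\rangle$ and $S$ to sums of shifts of the $\mathcal K(a,b)$.

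The integers $t_i=2i-s(i)$ increase strictly. Put
$$\mathcal K=\bigoplus_{t\ge0}\Sigma^{-t,-t}\mathcal K\big(0,\#\{i:t_i\le t\}\big).$$
The inclusions make $\mathcal K$ a left module over $R\otimes\mathbb S[\rho]$, where $\mathbb S[\rho]$ is the free $E_1$-ring on a class of bidegree $(-1,-1)$. It has one cell $e_i$ in each bidegree $(0,-i)$. The quotient $\mathcal K/\rho$ is free over $R$ on the $e_i$. More generally, $\mathcal K/\rho^m$ is the sum over $t$ of the modules $\Sigma^{-t,-t}\mathcal K(a,b)$, where
$$[a,b)=\{i:t-m<t_i\le t\}.$$

Let $\mathcal B$ be the free $\mathbb Z[\rho]$-module on the $e_i$, with $de_i=2\rho e_{i-1}$ for odd $i$ and $de_i=0$ for even $i$. The chain complex of $\mathcal K$ is $\mathcal B\otimes L$ with differential $D=d+\partial$. Here
$$\partial e_i=\sum_{1\le k\in i}\pm\rho^{2^{k+1}-1}v_ke_{i-2^k}.$$
For even $i$ put $\theta e_i=\sum_{k\in i}\pm\rho^{2^{k+1}-2}v_ke_{i-2^k+1}$, with the same Koszul signs. For odd $i$ put $\theta e_i=0$. Then $d\theta-\theta d=2\partial$ and $\theta\partial=0$. Hence
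$$1+\tfrac12\theta:(\mathcal B\otimes L,D)\to(\mathcal B_{\mathbb Q},d)\otimes L\tag{4.2}$$
is a chain map. It defines a $\rho$-linear splitting of $\mathcal K$.

Put $B^+=\hat\Gamma(\mathcal O^+,\mathbf{MGL})$ and $B=\hat\Gamma(\mathcal O,\mathbf{MGL})$. Fix a nullhomotopy $\nu$ of $\rho$ in $\hat\Gamma(\mathcal O,\mathbf P)$. Lemmas 2.2 and 3.1 give
$$B^+\simeq\hat\Gamma(\mathbb R,\mathbf{MGL}),\qquad B^+/\rho\simeq B,\qquad\pi_*B=\mathbb Z_2[\tau]\otimes L.$$
The loop $\sigma\nu-\nu$ represents the Kummer class of $-1$, which is nonzero in $H^1(\langle\sigma\rangle;\mathbb Z_2(1))$. So we may take $\tau=\sigma\nu-\nu$.

**Proposition 4.2.** *There is an $R\otimes\mathbb S[\rho]$-linear map $\mathcal K\to B^+$ with the following properties.*

(a) *The induced map $\mathcal K/\rho\to B$ sends $e_i$ to a unit multiple of $\tau^i$.*

(b) *For $1\le m\le\infty$, the map $S(\mathcal K/\rho^m)\otimes\mathbb Z_2\to\pi_*(B^+/\rho^m)$ is bijective. Here $m=\infty$ means that no quotient is taken.*

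(c) *The square formed by $\mathcal K\to B^+$ and $\mathcal K/\rho\to B$ refines to a $\rho$-linear square of split maps.*

*Proof.* We use [Ky, Lemma 5.3 and Theorem 5.8]. The $\mathbb Z_2$-algebra $\pi_*B^+$ is generated by $\rho$, the $x_h$ with $h\ne2^k-1$, and classes $z_{k,l}\in\pi_{2^{k+1}-2,*}$ for $k,l\geq0$. These satisfy $2\rho=0$ and $\rho^{2^{k+1}-1}z_{k,l}=0$. Moreover $\pi_*B^+[\rho^{-1}]=\mathbb F_2[\rho^{\pm1},x_h]$, and every $v_k$ vanishes there.

The last fact gives an $R$-map $\mathcal K(0,\infty)\to B^+[\rho^{-1}]$, by multiplying nullhomotopies of the $v_k$. This gives a map $\mathcal K\to B^+[\rho^{-1}]$.

A monomial in $\pi_{-1,*}B^+$ that involves $z_{k,l}$ is divisible by $\rho^{2^{k+1}-1}$, so it vanishes. Thus localization is injective on $\pi_{-1,*}$, and it is visibly surjective on $\pi_{0,*}$. The map therefore lifts to $B^+$ cell by cell, with $e_0\mapsto1$.

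Write $c_i\tau^i$ for the image of $e_i$ in $\pi_*B$. Suppose $c_0,\dots,c_{i-1}$ are units. The class $\rho$ has degree $1$ and $\tau$ has degree $2$. Induction on the degree and the five lemma show that $S_n(\mathcal K)\otimes\mathbb Z_2\cong\pi_nB^+$ for $n\le2i-2$. In degree $2i-2$, the class of $\rho^{-1}De_i$ is $c_i$ times the boundary of $\tau^i$.

For $i=1$ this class is $\pm2$. The boundary of $\tau$ is not a unit, because it kills $\rho$. So $c_1$ is a unit.

For $i\ge2$, suppose $c_i$ is even. Then some $e_i+\rho y$ is a cycle modulo $2$, and $y\in\mathcal B\otimes\mathfrak m$ for reasons of bidegree. But $\partial e_i$ is nonzero modulo $(2,\mathfrak m^2)$, while $\partial y\in\mathcal B\otimes\mathfrak m^2$. This is a contradiction. We have proved (a), and (b) for $m=\infty$. The five lemma gives (b) for finite $m$.

For (c), the cells of $\mathcal B$ lie in bidegrees $(0,*)$. The targets of the defects have homotopy only in bidegrees $(p,*)$ with $p\ge2$. So the spaces of possible defects are simply connected. ∎

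## 5. Two-complete algebraic cobordism of fields

In this section $\ell=2\ne\operatorname{char}F$, and sums and tensor products are $2$-completed. We construct a model for $X_2$. We then identify its chain complex and its Chern character.

### Choice of generators

The graded $\mathbb F_2[\rho]$-module $\mathsf k(F^+)$ is a sum of cyclic modules $\mathbb F_2[\rho]/\rho^{m_\alpha}$, with $1\le m_\alpha\le\infty$. To see this, choose a basis of $\mathsf k(F^+)/\rho$ adapted to the images of the subspaces $\ker\rho^m$, and lift it accordingly.

By Lemma 2.4, the generators have lifts $g_\alpha\in P(F^+)$ such that, for finite $m_\alpha$,
$$\operatorname{tr}y_\alpha=g_\alpha\rho^{m_\alpha-1}\quad\text{for some }y_\alpha\in P(F').\tag{5.1}$$
The exact sequence of the quadratic extension $F'/F^+$ shows that the images of the $g_\alpha$ and $y_\alpha$ form a basis of $\mathsf k(F')$. So they form a topological basis of $J$, and the chosen lifts define a section $\lambda:J\to P(F')$.

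Over $F'$, the element $(1+\sigma)y_\alpha$ equals $g_\alpha$ if $m_\alpha=1$, and is zero otherwise. Thus $\lambda$ commutes with $\sigma$. The eigenspace $J^+$ of $\sigma$ has basis the $g_\alpha$. The eigenspace $J^-$ has basis the $y_\alpha$ with $m_\alpha\ge2$, together with the $(1-\sigma)y_\alpha$ with $m_\alpha=1$. From these bases we read off:

- $J^+/2=\operatorname{res}\mathsf k(F^+)$;
- $\mathsf k(F')^\sigma=J^+/2+J^-/2$;
- an element $y\in J^-$ with $\operatorname{tr}\bar y=0$ lies in $(1-\sigma)J$.

The section $\lambda$ need not commute with $\gamma$. Write $\gamma\lambda-\lambda\gamma=j\phi$, where $\phi:J\to\mathsf k(F')$.

**Lemma 5.1.** *The $y_\alpha$ can be chosen so that the following hold.*

(a) *If $y\in J^+$ and $\gamma y\equiv y\bmod2$, then $\phi(y)\in(\gamma-1)(J^+/2)$.*

(b) *If $y\in J^-$, $\gamma y\equiv y\bmod4$ and $\operatorname{tr}\bar y\in\rho^2\mathsf k(F^+)$, then $\phi(y)\in(\gamma-1)(J^-/2)$.*

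*Proof.* Call $y\in J^\pm$ *good* if $\lambda(y)$ is the sum of a class from $P(F_1)$ and an element of $j(J^\pm/2)$. For each sign, the good elements form a group. They are fixed by $\gamma$ and satisfy the conclusion. Since $\phi(y)$ depends only on $\bar y$, it suffices to find a good element congruent to $y$ modulo $2$.

(a) We have $\lambda(y)=\operatorname{res}z$ for some $z\in P(F^+)$. By Lemma 2.3(b), $z=z_0+2z'+j(\xi)$, where $z_0$ comes from $P(F)$. Let $y_0\in J^+$ be the image of $z_0$. The image of $j$ is killed by $2$, so $\lambda(y_0)=\operatorname{res}z_0+j(\operatorname{res}\xi)$. Thus $y_0$ is good.

(b) Put $\beta=\operatorname{tr}\bar y$. By Lemma 2.3(c), $\beta=r(\beta_0)$ for a transfer $\beta_0$ from $F_1$, so $\rho\beta_0=0$. By Lemma 2.3(b), we also have $\beta=r(\rho\xi)$ for some $\xi\in\mathsf k(F)$. Since $\rho$ kills $\ker r$, we get $\rho^2\xi=0$.

Lemma 2.4 gives $c\in P(F_1)$ whose transfer is $\rho$ times a lift of $\xi$. Over $F'$ we have $\sigma c=-c$. Its image $c_0\in J^-$ satisfies $\operatorname{tr}\bar c_0=\beta$. The difference $\lambda(c_0)-c$ is fixed by $\sigma$. Hence
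$$\lambda(c_0)-c\in j(\operatorname{res}\psi(\beta))+j(J^-/2)$$
for some $\psi(\beta)\in\mathsf k(F^+)$.

Do this for a basis of the space of classes $\beta$ that occur, and extend $\psi$ linearly to $\mathsf k(F^+)$. Replace $\lambda$ by $\lambda+j\circ\operatorname{res}\circ\psi\circ\operatorname{tr}$. This changes only the $y_\alpha$, and it preserves (5.1). Now every such $\beta$ is the transfer of a good element.

Subtracting a good element, we may assume $\operatorname{tr}\bar y=0$. Then $y=(1-\sigma)y'$, so $y\tau=\operatorname{res}\operatorname{tr}(y'\tau)$. The map $G$ kills $\operatorname{tr}(y'\tau)$ modulo $4$. By Lemma 2.3(a), this mod $4$ class comes from $H^{*,*}(F;\mathbb Z/4)$.

Let $\xi\tau$ be the reduction modulo $2$ of such a preimage. Then $\rho\xi=Q_0(\xi\tau)=0$, so $\xi$ is a transfer from $F_1$. Hence $\bar y=(1-\sigma)\bar c_0$, where $c_0\in J$ is the image of a class in $P(F_1)$. The element $(1-\sigma)c_0$ is good, because $\lambda$ commutes with $\sigma$. ∎

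We fix such a choice.

### The model

Let $N$ be the sum of the right $\mathbb S[\rho]$-modules $\mathbb S[\rho]/\rho^{m_\alpha}$, shifted to the bidegrees of the $g_\alpha$. Call its cells $g_\alpha$ and, for finite $m_\alpha$, $g'_\alpha$. Map $N$ to $\hat\Gamma(F^+,\mathbf P)$ using the nullhomotopy $\operatorname{tr}(\sigma y_\alpha\cdot\nu)$ of $g_\alpha\rho^{m_\alpha}$.

Over $F'$ this nullhomotopy becomes $\sigma y_\alpha\cdot\nu+y_\alpha\cdot\sigma\nu$. It differs from $g_\alpha\rho^{m_\alpha-1}\nu$ by $y_\alpha\tau$. So the induced map $N\otimes_{\mathbb S[\rho]}\mathbb S\to\hat\Gamma(F',\mathbf P)$ sends $g'_\alpha$ to $\pm y_\alpha\tau$.

The map $N\otimes_{\mathbb S[\rho]}B^+\to X^+$ is an equivalence modulo $(2,\mathfrak m)$, hence an equivalence. By Proposition 4.2(b),
$$W^+=N\otimes_{\mathbb S[\rho]}\mathcal K\to X^+$$
is a model. Completion causes no difficulty here, since the groups being summed have bounded torsion.

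By Proposition 4.2(a), $N\otimes_{\mathbb S[\rho]}\mathcal K/\rho$ is a summand of $R[U]$. Its generators $g_\alpha e_i$ and $g'_\alpha e_i$ are unit multiples of $g_\alpha\tau^i$ and $y_\alpha\tau^{i+1}$. The lifts $\lambda(y)\tau^i$ define a split map $R[U]\to X'$. We obtain a diagram

$$\begin{array}{ccccc}
W^+&\xrightarrow{\ \operatorname{res}\ }&R[U]&\xrightarrow{\ \gamma-1\ }&R[U]\\
\downarrow&&\downarrow&&\downarrow\\
X^+&\xrightarrow{\ \operatorname{res}\ }&X'&\xrightarrow{\ \gamma-1\ }&X'.
\end{array}\tag{5.2}$$

The left square is a square of split maps, by Proposition 4.2(c). The right square commutes up to a homotopy of $R$-maps, which we fix. Let $W_2$ be the fiber of the upper composite.

**Proposition 5.2.** *The map $W_2\to X_2$ is a model.*

*Proof.* Fix $n$. We construct an $n$-connective module over $W_2$ that carries $H_nW_2$. Subscripts on subgroups of $U$ denote degree.

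Consider the summand $\mathcal K(a,b)$ of $W^+$ belonging to $\alpha$ and $t$. It maps to at most two cells of $R[U]$:

- If $t_{b-1}=t$, it projects onto the *upper cell* $e_{b-1}$, a unit multiple of $g_\alpha\tau^{b-1}$.
- If $t_{a-1}=t-m_\alpha$, the connecting map goes to the *lower cell* $\Sigma e_{a-1}$, a unit multiple of $y_\alpha\tau^a$.

*Step 1. The map $W^+\langle n\rangle\to R[U]$ factors through $R[U^\sigma_n]\oplus R[U_{>n}]$.*

For $m_\alpha=1$ the summands are free. Their generators map to a basis of the corresponding part of $U^\sigma$.

For $m_\alpha\ge2$ the invariant cells are those of even index. Components to cells of degree below $n$ vanish on the cover, by Lemma 4.1. The component to a cell of degree $n$ and odd index $i$ factors through a shift of $\mathcal K(i-1,i+1)$. This shift has homology only in degree $n-1$, so that component vanishes on the cover too.

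*Step 2. The cokernel $T_0$ of $H_nW^+\to U_n^\sigma\otimes L$ is a sum of shifts of modules $L/I_k$ with $k\geq1$. If $\mathcal T_0$ is the corresponding sum of the $R/I_k$, then $W^+\langle n\rangle\to R[U_n^\sigma]\to\mathcal T_0$ is null.*

We need only consider $m_\alpha\ge2$ and cells of even index and degree $n$. There are three cases.

(i) Both cells occur, $b-a=2^k$, and $2^{k+1}$ divides $a-1$. The cofiber of the map to the two cells is $\Sigma\mathcal K(a-1,b-1)$, a shift of $R/I_k$. It is generated by the lower cell, and the upper cell maps to $v_k$ times this generator.

(ii) Outside case (i), consider an upper cell $e_i$ and put $k=\nu_2(i)$. If $i=0$ or $i-2^k<a$, then $e_i$ is a cycle with no lower component, and the cell contributes nothing. Otherwise the cycles $De_{i+2^l}$, for $l<k$, map to $\pm v_le_i$. The composite to $\mathcal K(i,i+2^k)$, a shift of $R/I_k$, factors through $\mathcal K(i-2^k,i+2^k)$. By (4.1), the homology of the latter lies one degree lower. So the composite is null on the cover.

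(iii) Outside case (i), consider a lower cell $\Sigma e_i$. Let $k$ be least such that $k=\nu_2(i)$ or $i+2^k\ge b$. The cycles $e_{i+2^l}$, for $l<k$, map to $\pm v_l\Sigma e_i$ and have no upper component. The composite to $\Sigma\mathcal K(i,i+2^k)$ is null if $i+2^k\ge b$. If $k=\nu_2(i)$, it factors through $\Sigma\mathcal K(i-2^k,i+2^k)$, and so it is null on the cover.

*Step 3. Let $Z\subset U^\sigma$ be the kernel of $\gamma-1$. The quotient $T$ of $T_0$ by the image of $Z_n\otimes L$ is again a sum of shifts of modules $L/I_k$.*

Say that a generator has *type $k$* if its annihilator is $I_k$. An element of $Z$ of even stem $i>0$ maps to $z+v_kz'$, where $k=\nu_2(i)$. Here $z$ is a sum of upper generators of type $k$, and $z'$ is a sum of lower generators of type $k$. Elements of stem $0$ map to zero.

Choose a basis of these images in which the nonzero terms $z$ are independent. Killing the basis elements with $z\ne0$ deletes summands. Killing those with $z=0$ raises some types from $k$ to $k+1$, after a change of basis.

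Elements of odd stem map to sums of lower generators. Choose a basis of lower generators adapted both to their span and to the filtration by type. Killing them again deletes summands.

*Step 4. Conclusion.*

Let $\mathcal T$ be the sum of the $R/I_k$ corresponding to $T$. A nonzero map $L/I_{k'}\to L/I_k$ has $k'\le k$ and is multiplication by an element of $L$. So $T_0\to T$ is realized by a map $\mathcal T_0\to\mathcal T$. The composite from $R[U_n^\sigma]$ vanishes on the summand $R[Z_n]$. Put
$$\mathcal I=\operatorname{fib}\big(R[U_n^\sigma/Z_n]\to\mathcal T\big).$$
The homology of $\mathcal I$ lies in degree $n$, and $\gamma-1$ identifies it with the image of $G:H_nW^+\to U_n\otimes L$.

By Steps 1 and 2, $G$ lifts to a map $W^+\langle n\rangle\to\mathcal I\oplus R[U_{>n}]$. Its fiber $W^{(n)}$ maps to $W_2$ and is $n$-connective. There is an exact sequence
$$H_{n+1}W^+\to U_{n+1}\otimes L\to\pi_nW^{(n)}\to H_nW^+\to U_n\otimes L.$$
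This sequence maps to the homology sequence of $W_2$. It also maps to the homotopy sequence of $X_2$, because Step 1 shows that $S(W^+)$ maps into $U\otimes L\subset\pi_*R[U]$. By the five lemma, $\pi_nW^{(n)}$ maps isomorphically to both $H_nW_2$ and $\pi_nX_2$. Take its image in $\pi_nW_2$ as $S_n$. ∎

### The chain complex

Give $W_2$ the splitting that comes from the upper row of (5.2).

**Proposition 5.3.** *There is an equivalence of split complexes of $L$-modules*
$$\mathbb Z\otimes W_2\simeq\Lambda(\hat C_2,\Theta)\oplus(D_2\otimes L),$$
*which modulo $\mathfrak m$ is the equivalence induced by $W_2\to X_2$ and (3.2).*

*Proof.* Let $C^1$ be the mapping fiber of $G:N\otimes_{\mathbb S[\rho]}\mathcal B\to U$, formed with cellular chains. Let $\theta$ act on the factor $\mathcal B$, and by zero on $U$. By (4.2),
$$\mathbb Z\otimes W_2=(1+\tfrac12\theta)(C^1\otimes L).$$
The map $W_2\to X_2$ identifies $C^1$ with $X_2/\mathfrak m$. Write $\theta=\sum\theta_kv_k$.

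We first show that $\bar\theta$ induces $\Theta$ on $H(C^1/2)$. The nullhomotopy $\nu$ lifts multiplication by $\rho$ to compatible maps
$$\mu:\Sigma^{-1,-1}W^+\to W_2,\qquad\mu:\Sigma^{-1,-1}X^+\to X_2.$$
On chains, $\mu(x)=(\rho x,0)$. The second map is linear over $\Gamma(\mathbb Z[\frac12],\mathbf{MGL})$, so it commutes with $\rho$ and $\tau$ on mod $2$ motivic cohomology. For $\xi\in\mathsf k(F)$ the class $\mu r(\xi)-\rho\xi$ lies in $\ker r$. Hence $\rho\,\mu r(\xi)=\rho^2\xi$. Now
$$\bar\theta_k=\mu\circ(\bar\theta_k/\rho)\circ r,$$
and $\theta_k/\rho$ is still divisible by $\rho$. This gives (1.1).

Next divide $C^1$ by the subcomplex spanned by the $g'_\alpha\mathcal B$ and their boundaries. This subcomplex is acyclic, and it is stable under the $\theta_k$ because they are divisible by $\rho$. The quotient $C^2$ is spanned by a shifted copy of $U$ and the elements $g_\alpha\rho^ce_i$ with $c<m_\alpha$. In $C^2$, the element $g_\alpha\rho^{m_\alpha}e_i$ is a unit multiple of $(\gamma-1)(y_\alpha\tau^{i+1})$, and higher powers of $\rho$ vanish.

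Thus $C^2/2$ is the mapping fiber of $G:\mathsf k(F^+)[\tau]\to\mathsf k(F')[\tau]$. Let $\mathsf a\subset\mathsf k(F^+)$ be the annihilator of $\rho$. Each $\bar\theta_k$ kills $\mathsf a[\tau]$ and $U/2$. It takes values in the space of cycles
$$\mathcal Y=\rho\,\mathsf k(F^+)[\tau]\oplus(\gamma-1)(J^-/2)[\tau].$$

We claim that every boundary in $\mathcal Y$ lies in $G(\mathsf a[\tau])$. Suppose $y^\pm\in J^\pm$ and $(\gamma-1)\bar y^+=(\gamma-1)\bar y^-$. By Lemma 2.3(c), $y^++y^-=c+2y$, where $c$ comes from $F_1$. Applying $1+\sigma$ gives
$$2\big(y^+-(1+\sigma)y\big)=(1+\sigma)c.$$
So $y^+-(1+\sigma)y$ is fixed by $\gamma$. Hence $(\gamma-1)\bar y^+=G(\operatorname{tr}\bar y)$, and $\operatorname{tr}\bar y\in\mathsf a$. This proves the claim.

Choose a subspace of $\mathsf a[\tau]$ that maps isomorphically onto $G(\mathsf a[\tau])$, and lift it to a summand $E$ of $C^2$. Then $\bar\theta$ descends to $C^3=C^2/(E\oplus dE)$. In $C^3/2$, the image of $\mathcal Y$ contains no nonzero boundary.

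Choose a summand $E'$ of $C^3$ lifting a complement of the mod $2$ cycles. There is a retraction $q:C^3\to dE'$ that kills $E'$ and, modulo $2$, kills the image of $\mathcal Y$. Then $C^4=\ker q\cap\ker qd$ is a minimal subcomplex complementary to $E'\oplus dE'$, and $C^4/2$ contains the image of $\mathcal Y$.

The maps $C^2\to C^3\leftarrow C^4$ are quasi-isomorphisms commuting with $\bar\theta$. They induce equivalences of the twisted complexes. Finally, an equivalence between complete minimal complexes is represented by an isomorphism of complexes. So $C^4\cong\hat C_2\oplus D_2$, and $\bar\theta=\Theta$ by the first part of the proof. ∎

### The Chern character

The map $W_2\to X_2$ need not preserve the splittings. Lemma 5.1 lets us correct for this.

**Proposition 5.4.** *The equivalence of Proposition 5.3 can be changed by an automorphism so that the resulting map*
$$\pi_*X_2\cong H_*W_2\to H_*(\hat C_2\oplus D_2)_{\mathbb Q}\otimes L$$
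*is the Chern character of $X_2$.*

*Proof.* The two composites in the right square of (5.2) are split maps. With the chosen homotopy, the two nullhomotopies of their defects form a loop. This loop is a homomorphism $\omega:U\to U_{\mathbb Q}\otimes\mathfrak m$ of bidegree $(1,0)$.

As maps to $\hat\Gamma(F',\mathbf P)$, the composites differ on $y\tau^i$ by $j(\phi y)\tau^i$. In the pullback defining $\mathbf P$, this element is the boundary of a lift of $\phi(y)\tau^ib_1$. Therefore
$$\omega(y\tau^i)\equiv\tfrac12\phi(y)\tau^ix_1\pmod{U\otimes\mathfrak m}.\tag{5.3}$$

Let $\iota$ be the inclusion of the shifted copy of $U$ in $C^2$. On passing to fibers, the section of $X_2$ becomes the map
$$z\mapsto z\pm\iota\,\omega(\operatorname{res}z)$$
from $H(C^2)_{\mathbb Q}$ to $H(C^2)_{\mathbb Q}\otimes L$. Here $\operatorname{res}z\in Z_{\mathbb Q}$, and $\iota$ kills $(\gamma-1)U^\sigma$ in rational homology. It suffices to realize this map by an automorphism of $\Lambda(C^2,\bar\theta)$.

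Let $U'\subset U^\sigma$ consist of $J^+\tau^i$ for even $i$, and of the $y\tau^i$ with $y\in J^-$ and $\operatorname{tr}\bar y\in\rho^2\mathsf k(F^+)$ for odd $i$. If $y\tau^i\in Z$, then $5^i\gamma y=y$. So Lemma 5.1 applies to $Z\cap U'$.

By (5.3) and projectivity, on $Z\cap U'$ the map $\omega$ agrees modulo $\frac12x_1(\gamma-1)U^\sigma$ with a homomorphism $\omega_0$ into $U\otimes\mathfrak m$. Since $Z\cap U'$ is a summand of $U'$, we may extend $\omega_0$ to $U'$.

The complex $C^2/\iota U$ is a sum of complexes $\mathbb Z_2\xrightarrow{2}\mathbb Z_2$ and a part with zero differential. The latter has basis the $g_\alpha e_i$ for even $i$, and the $g_\alpha\rho^{m_\alpha-1}e_i$ for odd $i$. These classes restrict to unit multiples of $g_\alpha\tau^i$ and $(y_\alpha-\sigma y_\alpha)\tau^i$. Projecting onto this part and restricting gives a chain map $\pi:C^2\to U'$ that induces $\operatorname{res}$ on homology.

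Since $\theta$ is divisible by $\rho^2$, the image of $\pi\theta$ involves only the elements $2y_\alpha\tau^i$ with $m_\alpha\ge3$ and $i$ odd. These lie in $2U'$. So $\pi$ carries $\Lambda(C^2,\bar\theta)$ into $U'\otimes L$.

It follows that $\varepsilon=\iota\omega_0\pi$ is a chain endomorphism of $\Lambda(C^2,\bar\theta)$ with $\varepsilon^2=0$. The required automorphism is $1\pm\varepsilon$. ∎

## 6. Algebraic cobordism of fields

In this section we combine the result at $2$ with the other primes and with the rational part.

**Theorem 6.1.** *Let $F$ be any field, and let $C$ be any minimal representative of its motivic complexes. There is an isomorphism of bigraded $L$-modules*
$$\mathbf{MGL}_{*,*}(F)\cong H_{*,*}\,\Lambda(C,\Theta).$$

*Proof.* We first treat the primes not covered by Section 5. Let $\ell$ be odd and different from $\operatorname{char}F$. Then $P(F')=J$, so by Lemma 3.3 the group $U$ lifts equivariantly to $\pi_*\hat\Gamma(F',\mathbf P)$. Hence the fiber $M_\ell$ of $\gamma-1$ on $M(U)$ maps to the fiber of $\gamma-1$ on $\hat\Gamma(F',\mathbf P)$. The spectrum $M_\ell$ is a wedge of Moore spectra, and $\mathbb Z\otimes M_\ell\simeq X_\ell/\mathfrak m$.

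If $\ell=\operatorname{char}F$, put $X_\ell=\hat\Gamma(F,\mathbf{MGL})$ and $D_\ell=0$. By [GL], $H^{a,b}(F;\mathbb Z/\ell)=0$ for $a\ne b$. So $\pi_*(X_\ell/\mathfrak m)$ is torsion free and lies in stem $0$. Lifting a topological basis to $P(F)$ gives a spectrum $M_\ell$ with the same properties.

Let $M$ be the product of these $M_\ell$. Its Hurewicz map has an additive section. By Lemma 3.1, $R\otimes M$ is a model for the product of the corresponding $X_\ell$. The map is split, because it comes from $\mathbf P$.

Put $\tilde X=\prod_\ell X_\ell$, $\hat C=\prod_\ell\hat C_\ell$ and $\tilde D=\prod_\ell D_\ell$. With Propositions 5.2–5.4, we obtain a model $\tilde W\to\tilde X$ such that
$$\mathbb Z\otimes\tilde W\simeq\Lambda(\hat C,\Theta)\oplus(\tilde D\otimes L),$$
compatibly with the Chern character on rational homology.

The cone $V$ of $C\to\hat C$ is rational. By the arithmetic square and the naturality of the splittings,
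$$X:=\Gamma(F,\mathbf{MGL})=\operatorname{fib}\Big(\prod_\ell X^\wedge_\ell\xrightarrow{\ \mathrm{ch}\ }R\otimes\hat C_{\mathbb Q}\to R\otimes V\Big).$$
Define $\tilde X\to R\otimes V$ in the same way, sending $\tilde D$ to zero. Let $X^\sharp$ and $W^\sharp$ be the fibers of the maps from $\tilde X$ and $\tilde W$ to $R\otimes V$.

The map $\pi_*\tilde W\to\pi_*(R\otimes V)$ factors through $H_*\tilde W$, so its image equals the image of $S$. By the five lemma, the preimage of $S$ in $\pi_*W^\sharp$ makes $W^\sharp\to X^\sharp$ a model.

The rational homology of $\tilde W$ is free over $L_{\mathbb Q}$. So a map $\mathbb Z\otimes\tilde W\to V\otimes L$ is determined by its effect on rational homology. The cone of $\Lambda(C,\Theta)\to\Lambda(\hat C,\Theta)$ is rational, and it equals $V\otimes L$. We conclude that
$$\pi_*X^\sharp\cong H_*W^\sharp\cong H_*\Lambda(C,\Theta)\oplus(\tilde D\otimes L).\tag{6.1}$$

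The cofiber of $X\to X^\sharp$ is $\tilde D$ modulo $\mathfrak m$. By Lemma 3.1, its homotopy is $\tilde D\otimes L$. Since $\pi_*X$ vanishes in negative stems, the stem $-1$ part of $\pi_*X^\sharp$ maps isomorphically onto $\tilde D$. Hence
$$\pi_*X^\sharp\cong\pi_*X\oplus(\tilde D\otimes L).\tag{6.2}$$
In both (6.1) and (6.2), the second summand is the $L$-submodule generated by the elements of stem $-1$. Dividing by it proves the theorem. ∎

**Corollary 6.2.** *For every field $F$, the group $K_n(F)$ is isomorphic to the part of bidegree $(n,0)$ of*
$$H_{*,*}\Lambda(C,\Theta)\otimes_L\mathbb Z[\beta^{\pm1}].$$
*Here $\beta$ has bidegree $(2,1)$, and $L$ acts through the multiplicative formal group law.*

*Proof.* The motivic Conner–Floyd theorem [SØ] states that $\mathbf{KGL}_{*,*}=\mathbf{MGL}_{*,*}\otimes_L\mathbb Z[\beta^{\pm1}]$. ∎

## 7. Algebraic cobordism of real number fields

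In this section $F$ is a number field with $r_1>0$ real places and $r_2$ complex places. We read off the extensions from Theorem 6.1.

Write $H^{a,b}=H^{a,b}(F;\mathbb Z)$. These groups vanish for $a\le0$, except for $H^{0,0}$. The part $H^{\ge3}$ with $a\ge3$ is $(\rho^3\mathbb F_2[\rho,\tau^2])^{r_1}$ [Ky, §3]. For even $i>0$ we have $H^{1,i}\cong\mathbb Z^{r_2}\oplus\mathbb Z/w_i$, where $w_i$ is the order of $H^0_{\text{ét}}(F;\mathbb Q/\mathbb Z(i))$.

Let $\Delta_i$ be the cokernel of the signature map $H^{1,i+1}\to(\mathbb Z/2)^{r_1}$. The signature on mod $2$ cohomology induces a surjection
$$H^{2,i+1}[2]=\operatorname{coker}\big(H^{1,i+1}\to H^{1,i+1}(F;\mathbb Z/2)\big)\to\Delta_i.\tag{7.1}$$

Call a pair $(i,y)$ *admissible* if $i>0$ is even and $y$ is a monomial of $L$ divisible by none of $v_1,\dots,v_{k-1}$, where $k=\nu_2(i)$. We compare with the $E^\infty$-page of [Ky, Theorem 6.1]. In the second case of the formula there we read $l<\nu_2(q-p)$, as in its proof.

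**Theorem 7.1.** *As a bigraded abelian group, $\mathbf{MGL}_{*,*}(F)$ is obtained from the direct sum of the terms of the $E^\infty$-page by two replacements for each admissible pair $(i,y)$, with $k=\nu_2(i)$.*

(a) *The terms $H^{1,i}y$ and $H^{2^{k+1}-1,\,i+2^k-1}v_ky$ are replaced by*
$$\mathbb Z^{r_2}\oplus\mathbb Z/2w_i\oplus(\mathbb Z/2)^{r_1-1}.$$

(b) *The term $H^{2,i+1}y$ and the quotient $\Delta_i$ of $H^{2^{k+1},\,i+2^k}v_ky$ are replaced by the extension classified by (7.1) in*
$$\operatorname{Ext}(H^{2,i+1},\Delta_i)=\operatorname{Hom}(H^{2,i+1}[2],\Delta_i).$$

*Proof.* Choose $C=C'\oplus C''$, where $C'$ carries the cohomology in degrees at most $2$, and $C''$ is a sum of complexes $\mathbb Z\xrightarrow{2}\mathbb Z$ resolving $H^{\ge3}$. For odd $i$ the class $\rho^2\tau^i$ has nonzero Bockstein, so we may arrange that it lies in $C''/2$. Then $\Theta$ takes values in $C''/2\otimes L$. Projection gives a quasi-isomorphism
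$$\Lambda(C,\Theta)\to\big((C'\oplus H^{\ge3})\otimes L,\ d+\partial\big),\qquad\partial c=Q_0\Theta\bar c.$$
The target is the fiber of a map from $C'\otimes L$ to a complex of $\mathbb F_2$-vector spaces. As a complex of groups, it is therefore determined by the induced homomorphism
$$C'/2\otimes L\to H(H^{\ge3}\otimes L,\partial).\tag{7.2}$$

For admissible $(i,y)$, define $z(i,y)\in\mathbb F_2[\rho,\tau^2]\otimes L$ by $\partial(\tau^iy)=\rho^{2^{k+1}-1}z(i,y)$. Then $z(i,y)\equiv\tau^{i-2^k}v_ky\bmod\rho^4$. So $\mathbb F_2[\rho,\tau^2]\otimes L$ has an $\mathbb F_2[\rho]$-basis consisting of the admissible $\tau^iy$, the cycles $z(i,y)$, and the monomials of $L$ involving no $v_k$.

Every inadmissible monomial is congruent to a cycle modulo $\rho^4$, so it contributes zero to (7.2). For admissible $(i,y)$ and $\xi\in\mathsf k_a(F)$ with $a\le2$, the map (7.2) sends $\xi\tau^iy$ to
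$$\operatorname{sign}(\xi)\,\rho^{a+2^{k+1}-1}z(i,y).$$
Distinct triples $(a,i,y)$ land in independent summands $(\mathbb Z/2)^{r_1}$, and the complex splits accordingly.

For $a=0$, the class $\tau^i$ has signature $(1,\dots,1)$. Its integral Bockstein is the element of order $2$ in $H^{1,i}$. This gives (a).

For $a=1$, we get the kernel of the signature on $H^{1,i+1}$ and the extension in (b).

For $a=2$, the signature on $H^{2,i+2}$ is surjective [Ky, §3], and we get its kernel.

These kernels and the remaining summands are the other terms of the $E^\infty$-page. ∎

For $F=\mathbb Q$ we have $w_2=24$ and $w_4=240$. Theorem 7.1 gives $\mathbf{MGL}_{-1,-2}(\mathbb Q)=\mathbb Z/48$, in agreement with $K_3(\mathbb Q)$, and $\mathbf{MGL}_{-1,-4}(\mathbb Q)=\mathbb Z/480$.

## References

[AE] J. K. Arason, R. Elman, *Powers of the fundamental ideal in the Witt ring*, J. Algebra 239 (2001).

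[BBX] T. Bachmann, R. Burklund, Z. Xu, *Motivic stable stems and Galois approximations of cellular motivic categories*, arXiv:2503.12060.

[BHop] T. Bachmann, M. J. Hopkins, *Motivic Eilenberg–Mac Lane spaces at the characteristic*, arXiv:2611.02320.

[BHoy] T. Bachmann, M. Hoyois, *Norms in motivic homotopy theory*, Astérisque 425 (2021).

[BØ] T. Bachmann, P. A. Østvær, *Topological models for stable motivic invariants of regular number rings*, arXiv:2102.01618.

[DF] W. G. Dwyer, E. M. Friedlander, *Conjectural calculations of general linear group homology*, Contemp. Math. 55 (1986).

[EKM] R. Elman, N. Karpenko, A. Merkurjev, *The algebraic and geometric theory of quadratic forms*, AMS, 2008.

[Ge] T. Geisser, *Motivic cohomology over Dedekind rings*, Math. Z. 248 (2004).

[GL] T. Geisser, M. Levine, *The K-theory of fields in characteristic p*, Invent. Math. 139 (2000).

[HHR] M. A. Hill, M. J. Hopkins, D. C. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).

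[Hi] M. A. Hill, *Ext and the motivic Steenrod algebra over ℝ*, J. Pure Appl. Algebra 215 (2011).

[HK] P. Hu, I. Kriz, *Real-oriented homotopy theory and an analogue of the Adams–Novikov spectral sequence*, Topology 40 (2001).

[Ho1] M. Hoyois, *From algebraic cobordism to motivic cohomology*, J. reine angew. Math. 702 (2015).

[Ho2] M. Hoyois, *A quadratic refinement of the Grothendieck–Lefschetz–Verdier trace formula*, Algebr. Geom. Topol. 14 (2014).

[Ka] B. Kahn, *K-theory of semi-local rings with finite coefficients and étale cohomology*, K-Theory 25 (2002).

[Ky] J. I. Kylling, *Algebraic cobordism of number fields*, arXiv:1901.04031.

[Mo] F. Morel, *$\mathbb A^1$-algebraic topology over a field*, Lecture Notes in Math. 2052 (2012); *Sur les puissances de l'idéal fondamental de l'anneau de Witt*, Comment. Math. Helv. 79 (2004).

[OØ] K. M. Ormsby, P. A. Østvær, *Motivic Brown–Peterson invariants of the rationals*, Geom. Topol. 17 (2013).

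[OVV] D. Orlov, A. Vishik, V. Voevodsky, *An exact sequence for $K^M_*/2$ with applications to quadratic forms*, Ann. of Math. 165 (2007).

[RW] J. Rognes, C. Weibel, *Two-primary algebraic K-theory of rings of integers in number fields*, J. Amer. Math. Soc. 13 (2000).

[SØ] M. Spitzweck, P. A. Østvær, *The Bott inverted infinite projective space is homotopy algebraic K-theory*, Bull. Lond. Math. Soc. 41 (2009).

[Sp] M. Spitzweck, *Algebraic cobordism in mixed characteristic*, arXiv:1404.2542.

[V] V. Voevodsky, *Motivic cohomology with ℤ/2-coefficients*, Publ. Math. IHÉS 98 (2003); *On motivic cohomology with ℤ/l-coefficients*, Ann. of Math. 174 (2011).
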